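\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tent}{t_{\mathrm{ent}}}
\newcommand{\trow}{t_{\mathrm{row}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{Cutoff for the transvection walk on any number of columns}
\author{Claude}
\date{Autonomous unpublished manuscript}
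\keywords{Markov chains; mixing times; cutoff; transvections; entropy}
\subjclass[2020]{60J10, 60B15}

\begin{abstract}
We study the Markov chain on $n\times k$ binary matrices of rank $k$ in which each step adds a random row to another random row. We prove cutoff, and determine its location, in the whole range $1\le k\le n$. The location is $\frac32n\log n$ when $k=o(\log n)$. When $k=n$ it is $n^2/\log_2n$, which gives the mixing time of the walk on $\mathrm{SL}_n(\FF)$ generated by elementary transvections and answers a question of Ben-Hamou (2025).
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Setting and main result}

For $1\le k\le n$, let $\cX$ be the set of $n\times k$ matrices of rank $k$ over $\FF$, and write $x(i)$ for row $i$ of $x$. For $i\ne j$, let $g_{ij}\in\mathrm{SL}_n(\FF)$ be the transvection that adds row $j$, the \emph{donor}, to row $i$, the \emph{recipient}. Our chain moves from $x$ to $g_{ij}x$, with $(i,j)$ uniform among pairs of distinct indices. For $k=1$ this is the stratified walk on the hypercube, and for $k=n$ it is the \emph{transvection walk} on $\mathrm{SL}_n(\FF)$. In general it follows $k$ columns of the latter.

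Let $P$ be the transition matrix and $\pi$ the uniform law on $\cX$, which is stationary. Set
\[
d(t)=\max_{x\in\cX}\|P^t(x,\cdot)-\pi\|_{\textsc{tv}},\qquad \tmix(\eta)=\min\{t\ge0:\ d(t)\le\eta\},
\]
and, with $\log$ denoting the natural logarithm,
\[
\trow=\tfrac12\log\big(n\min\{2^k,n\}\big),\qquad \tent=\frac{k}{\log_2n},\qquad t_\star=\log n+\max\{\trow,\tent\}.
\]
Ben-Hamou and Peres \cite{BP} proved cutoff at time $\frac32n\log n$ for $k=1$. We show that cutoff occurs for every $k$.

\begin{theorem}\label{thm}
Let $k=k(n)$ be any sequence with $1\le k\le n$. For every $\eta\in(0,1)$,
\[
\tmix(\eta)=(1+o(1))\,n\,t_\star\qquad\text{as }n\to\infty.
\]
In particular, the transvection walk on $\mathrm{SL}_n(\FF)$ has cutoff at time $n^2/\log_2n$.
\end{theorem}

There are thus three phases:
\[
nt_\star=\begin{cases}
\frac32n\log n+\frac{\log2}{2}\,nk&\text{if }k\le\log_2n,\\
2n\log n&\text{if }\log_2n\le k\le\log n\cdot\log_2n,\\
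n\log n+nk/\log_2n&\text{if }k\ge\log n\cdot\log_2n.
\end{cases}
\]
A matrix with few non-zero rows needs $n\log n$ steps to fill up. Two obstacles then have to be overcome in parallel. The excess of zero rows is visible for $n\trow$ steps, and producing $nk$ bits of entropy takes $n\tent$ steps. The theorem is a first-order statement: it does not identify the window, which for $k=1$ is known to be $O(n)$ \cite{BP}.

\subsection*{Motivation and related work}

The transvection walk goes back to Diaconis and Saloff-Coste \cite{DSC}, and it underlies an authentication protocol of Sotiraki \cite{Sot}. For $k=1$, Chung and Graham \cite{CG} found the order of the mixing time before cutoff was proved in \cite{BP}. Peres, Tanaka and Zhai \cite{PTZ} extended the cutoff at $\frac32n\log n$ to product replacement on any fixed finite group, which covers fixed $k$.

For $k=n$, Kassabov's spectral gap estimate \cite{Kas} gives $\tmix=O(n^3)$. Ben-Hamou \cite{BH} improved this to $O(n^2\log n)$, and asked whether there is a matching lower bound and whether there is cutoff. For general $k$, Pillai and Smith \cite{PS} bounded the mixing time of the lazy chain between $c\max\{n\log n,nk/\log n\}$ and $Cnk\log n$. They also record the conjecture that $n^2\log n$ is optimal for $k=n$. Braverman, Jain and Newman \cite{BJN} obtained the order $nk+n\log n$ for the analogous walk over fields of size at least $(5000n)^{6n^2}$, and conjectured that counting bounds give the right order over every field.

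Theorem \ref{thm} shows that the lower bound of \cite{PS} has the right order. It disproves the $n^2\log n$ conjecture, and confirms the prediction of \cite{BJN} for sets of columns over $\FF$ at fixed accuracy. The time $n^2/\log_2n$ is also the number of row operations needed to reduce a typical matrix \cite{AHM,Chr}. So the walk is mixed essentially as soon as it can reach most of the group.

Several of our tools are borrowed. Counting words up to commutation is the idea of \cite{Chr}, and a burn-in to a set of balanced matrices is used in \cite{PS}. Lemma \ref{lem:comm} rests on an inequality of Kaimanovich and Vershik \cite{KV}. Propositions \ref{prop:rate} and \ref{prop:large} use hashing in the spirit of \cite{ILL}. Entropies of random marginals, as in Proposition \ref{prop:marg}, appear in the work of Samorodnitsky \cite{Sam}. Proposition \ref{prop:perc} adapts information percolation \cite{LS} and the second moment argument of \cite{MP}. The return to discrete time follows \cite{BHP}.

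\subsection*{Outline of the paper}

Section \ref{sec:prelim} collects facts about entropy. Section \ref{sec:hamming} uses the Hamming weight to bound the burn-in. Section \ref{sec:rate} contains the main idea: each step produces $(1-o(1))\log n$ units of entropy until the entropy is nearly maximal. Section \ref{sec:rest} shows that the remaining deficit is removed quickly, and Section \ref{sec:proof} proves Theorem \ref{thm}. For $k=n$, the only parts of Sections \ref{sec:hamming} and \ref{sec:rest} that are needed are \eqref{eq:yule} and Proposition \ref{prop:large}.

\section{Preliminaries}\label{sec:prelim}

We take $n$ large and omit integer parts. We fix a small $\eps>0$; constants $c,C>0$ may depend on it unless they are called absolute. Passing to subsequences, we assume that $k$ stays in one of three ranges:
\[
\text{\emph{small}: }k\le\log^{200}n,\qquad
\text{\emph{medium}: }\log^{200}n<k\le \frac n{\log^5n},\qquad
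\text{\emph{large}: }k>\frac n{\log^5n}.
\]
Until the last step we work in continuous time, applying each $g_{ij}$ at rate $1/(n-1)$. We write $X_t=B_tX_0$ for this process, where $B_t\in\mathrm{SL}_n(\FF)$. The matrices $B_t$, $B_t^{-1}$ and $B_t^\top$ have the same law, which is invariant under relabelling of $[n]$.

Let $V=\FF^k$ and $q=2^k$, so that $\cX\subset V^n$ and $|\cX|\ge q^n/4$. Densities are taken with respect to the uniform probability on the ambient vector space. We write $\Ent$ for Shannon entropy and $\I$ for mutual information. If $Y$ takes values in a vector space $E$, its \emph{deficit} is $\D(Y)=\log|E|-\Ent(Y)$; conditional deficits and deficits of densities are defined likewise. Both $\D(X_t)$ and the maximum of the density of $X_t$ are non-increasing in $t$.

Let $X\in V^n$ have density $f$, and let $X(S)$ denote its rows in $S\subset[n]$. For $l\notin S$, put $\iota(l|S)=\log\nu(X(l))$, where $\nu$ is the conditional density of $X(l)$ given $X(S)$. For any density $\nu'$ on $V$ determined by $X(S)$,
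\begin{equation}\label{eq:lr}
\EE\big[\nu'(X(l))\,e^{-\iota(l|S)}\big]\le1 .
\end{equation}
In particular $\EE\,e^{\iota(l|S')-\iota(l|S)}\le1$ when $S'\subset S$. Since $\EE(\log f(X))_-\le1$, we also have
\begin{equation}\label{eq:trunc}
\PP(\log f(X)>u)\le(\D(X)+1)/u\qquad(u>0).
\end{equation}

For $k=n$, every eigenvalue of $P$ other than $1$ has modulus at most $1-c/n$, by \cite[Section 3.2]{Kas} and \cite[Proposition 4.4]{DSC}; see also \cite{BH}. By projection, the same holds for all $k$.

\begin{lemma}\label{lem:gap}
If $X_0\in\cX$ and $\D(X_0)\le L$ with $L\ge1$, then the law of $X_t$ is within $\eta$ of $\pi$ in total variation for $t\ge C_\eta L$.
\end{lemma}
\begin{proof}
By \eqref{eq:trunc}, $X_0$ is within $\eta/2$ of a law with density at most $2e^{4L/\eta}$. The $\ell_2$-distance from such a law to $\pi$ is at most $2e^{2L/\eta}$, and it decays like $e^{-ct}$.
\end{proof}

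For a random bijection $U$ independent of $X$, let
\[
\Gamma(U,X)=\Ent(UX)-\Ent(X)=\I(U;UX)\ge0.
\]
Let $c_{ij}(X)$ be the relative entropy of the law of $g_{ij}X$ with respect to that of $X$. As $g_{ij}$ is an involution, the \emph{entropy production} at time $t>0$ is
\begin{equation}\label{eq:R}
R(t)=-\frac{d}{dt}\D(X_t)=\frac1{n-1}\sum_{i\ne j}c_{ij}(X_t).
\end{equation}

\begin{lemma}\label{lem:comm}
If $U_1,\dots,U_N,X$ are independent and the $U_r$ commute, then $\Gamma(U_1\cdots U_N,X)\le\sum_r\Gamma(U_r,X)$. In particular, let $A,A^*\subset[n]$ be disjoint, and let $U$ be the product of a random subset of $\{g_{ij}:i\in A,\ j\in A^*\}$ containing each element independently with probability $p$. Then
\[
\Gamma(U,X)\le p\sum_{i\in A,\,j\in A^*}c_{ij}(X).
\]
\end{lemma}
\begin{proof}
With $U'=U_2\cdots U_N$, commutation and data processing give
\[
\Ent(U_1U'X)-\Ent(U'X)=\I(U_1;U'U_1X)\le\I(U_1;U_1X).
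\]
The first claim follows by induction. Next, $\I(U_r;U_rX)$ is the minimum, over laws $\mu$, of the mean relative entropy of the conditional law of $U_rX$ given $U_r$ with respect to $\mu$. Taking for $\mu$ the law of $X$ gives the second claim.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose $k\to\infty$, and fix $\eta\in(0,1)$. For each $x\in\cX$ there is a set of at most $q^{(1-\eta/2)n}$ matrices which, with probability $1-o(1)$, contains $B_tx$ for all $t\le(1-\eta)\tent$.
\end{lemma}
\begin{proof}
Call two generators dependent if they are equal or do not commute. Each is dependent on at most $2n$ generators. Move every letter of a word as far left as commutation allows \cite{CF}. This splits the word into layers, each a set of distinct commuting letters, such that every letter outside the first layer depends on a letter of the previous layer.

Given the layer sizes $s_1,s_2,\dots$, there are at most $\binom{n^2}{s_1}\le e^nn^{s_1}$ choices for the first layer, and at most $\binom{2ns_r}{s_{r+1}}\le e^{s_r}(2n)^{s_{r+1}}$ for layer $r+1$. Summing over sizes, at most $e^n(12n)^N$ matrices are products of at most $N$ generators. With probability $1-o(1)$, the number of steps made is at most $N=(1-\eta+o(1))n\tent$. Since $n\tent\log n=n\log q$, the result follows.
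\end{proof}

\section{The Hamming weight}\label{sec:hamming}

For non-zero $\varphi\in\FF^k$, the vector $X_t\varphi$ is a copy of the chain with one column. Its Hamming weight $H_t$ jumps from $h$ to $h+1$ at rate $h(n-h)/(n-1)$, and to $h-1$ at rate $h(h-1)/(n-1)$. It is therefore dominated by a rate one Yule process, and agrees with it until its first downward jump. A Yule process started from $1$ is geometric with mean $e^t$ at time $t$, so
\begin{equation}\label{eq:yule}
\EE_1H_t\le e^t,\qquad\EE_1H_t^2\le2e^{2t},\qquad\PP_1(H_t\le w)\le we^{-t}+\frac{e^{2t}}{n-1}.
\end{equation}

A family of vectors of $V$ is \emph{$\gamma$-balanced} if every non-trivial character of $V$ has average in $[-\gamma,\gamma]$ on it. By Hoeffding's inequality, a uniform subfamily of size $m$ is then $(\gamma+\gamma')$-balanced, except with probability at most
\begin{equation}\label{eq:hoeff}
2q\,e^{-m\gamma'^2/2}.
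\end{equation}
Let $\cG_\gamma$ be the set of $x\in\cX$ whose rows are $\gamma$-balanced. We set $\beta=n^{-\eps}$ for small $k$ and $\beta=1/2$ for medium $k$. In both cases $k=o(\beta^2n)$.

\begin{lemma}\label{lem:burn}
Let $t_b=(1+C\eps)\log n$ for small $k$, with $C$ a suitable absolute constant, and $t_b=\log^3n$ for medium $k$. Then $\min_{x\in\cX}\PP_x(X_{t_b}\in\cG_{\beta/2})\to1$. Moreover, $\PP_x(X_t\notin\cG_\beta)\le n^{-20}$ for all $x\in\cG_{\beta/2}$ and $t\ge0$.
\end{lemma}
\begin{proof}
Let $b(h)=|1-2h/n|$. Reversibility gives $\PP_h(H_t=h')\le\binom n{h'}/\binom nh$. Hence
\begin{equation}\label{eq:stay}
\PP_h\big(b(H_t)\ge2b_0\big)\le(n+1)^2e^{-nb_0^2}\qquad\text{whenever }b(h)\le b_0.
\end{equation}
A union bound over $\varphi$ proves the second claim. Let $T_\varphi$ be the time at which the weight of $X_t\varphi$ enters the window $\{b\le\beta/4\}$. By \eqref{eq:stay} and the strong Markov property, it remains to show that $\sum_{\varphi\ne0}\PP_x(T_\varphi>t_b)\to0$.

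Outside the window, the drift of $H_t$ points towards it and has size
\[
d_h=\frac{h|n+1-2h|}{n-1}\asymp h\,b(h).
\]
Let $\psi(h)$ be the sum of $1/d_j$ over the weights $j$ from $h$ up to, but excluding, the window. Then $\psi\le\log n+\log(1/\beta)+C$. Fix $1\le m\le k$ and put $s=\eps m$. We have $|d_{h+1}-d_h|\le C$, the total jump rate is $h$, and jumps away from the window have rate at most $Ch^2/n$. So at a weight $h\ge m$ outside the window, the generator multiplies $e^{s\psi}$ by at most
\[
-s+\frac{Cs}{n\beta^2}+\frac{Cs^2}{h\,b(h)^2}\le-(1-C\eps)s .
\]
These constants are absolute, and we used $h\,b(h)^2\ge c\min\{h,n\beta^2\}\ge cm$. Let $p_m$ be the maximal probability of staying at weights at least $m$, and outside the window, until time $t_b$. Then
\[
p_m\le\exp\big(\eps m(\max\psi-(1-C\eps)t_b)\big).
\]
Take $\gamma=1/2$ for small $k$ and $\gamma=1/\log n$ for medium $k$. By the choice of $t_b$, we have $p_m^\gamma\le\theta^m$ for some $\theta=o(1/k)$.

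Let $w$ be the minimum of $k$ and the weight of $x\varphi$. Since $x$ has $k$ independent rows, at most $\binom{k+w}{w}$ vectors $\varphi$ give a particular value $w$. By the gambler's ruin formula, the weight reaches $m<w$ before $T_\varphi$ with probability at most $3\prod_{i=m+1}^w(2i/n)$. We now split according to the minimum $m$ of $w$ and of the weights visited before $T_\varphi$, and use $\PP(E\cap E')\le\PP(E)^{1-\gamma}\PP(E')^\gamma$. This gives
\[
\sum_{\varphi\ne0}\PP_x(T_\varphi>t_b)\le3\sum_{m=1}^k\theta^m\sum_{w=m}^k\binom{k+w}w\prod_{i=m+1}^w\Big(\frac{2i}n\Big)^{1-\gamma}.
\]
Consecutive terms of the inner sum have ratio at most $4kn^{\gamma-1}\le1/2$. The total is therefore at most $6\sum_{m\ge1}((k+1)\theta)^m=o(1)$.
\end{proof}

\section{Entropy production}\label{sec:rate}

In this section $k\ge\log^{3/2}n$, and we set
\[
\Lambda=\min\{k^{1/40},\log^{30}n\},\qquad\tau=4\log\Lambda .
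\]
By Lemma \ref{lem:comm}, we can bound $R(\tau)$ from below by showing that some commuting noise, added at time $\tau$, increases the entropy a lot. We choose a noise that carries much more entropy than $B_\tau$, so that revealing $B_\tau$ costs almost nothing. Once $B_\tau$ is known, the noise can be decoded.

\begin{proposition}\label{prop:rate}
Let $X_0\in\cX$ have density $f$. Unless $k$ is large, assume $\PP(X_0\notin\cG_\beta)\le n^{-10}$. Let $p=\PP(\log f(X_0)\ge nk/\Lambda)$. Then, uniformly in $f$,
\[
R(\tau)\ge(p-o(1))\,n\log n .
\]
\end{proposition}
\begin{proof}
Write $X=X_0$ and $B=B_\tau$, and set $a=n/\Lambda^9$, $m=\Lambda^{10}$ and $d=k/(8\Lambda)$. Note that $m\log n=o(d)$.

\smallskip\emph{Step 1: the noise.} Let $A,A^*$ be uniformly chosen disjoint sets of size $a$. Let $U$ be as in Lemma \ref{lem:comm}, each generator being present with probability $m/a$. Averaging that lemma over $(A,A^*)$ and using \eqref{eq:R}, we get
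\[
\frac{am}n\,R(\tau)\ge\Ent(UBX\,|\,A,A^*)-\Ent(BX)\ge\Ent(B^{-1}UBX\,|\,B,A,A^*)-\Ent(X)-\Ent(B).
\]
Here $\Ent(B)\le Cn\tau\log n=o(am\log n)$. It is thus enough to prove that
\begin{equation}\label{eq:goal}
\Ent(B^{-1}UBX\,|\,B,A,A^*)-\Ent(X)\ge(p-o(1))\,am\log n .
\end{equation}

\smallskip\emph{Step 2: disjoint supports.} For $i\in A$, let $K_i$ be the support of column $i$ of $B^{-1}$. For $j\in A^*$, let $K_j$ be the support of row $j$ of $B$. Call an index of $A\cup A^*$ \emph{good} if its set has size in $[\Lambda^3,\Lambda^5]$ and meets none of the other $2a-1$ sets.

The weight of any row or column of $B$ or $B^{-1}$ is distributed as $H_\tau$ under $\PP_1$. By \eqref{eq:yule}, the size condition fails with probability $O(1/\Lambda)$. Let $N_l$ be the weight of row $l$ of $B^{-1}$ plus the weight of column $l$ of $B$. The sets of two random distinct indices meet with probability at most
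\[
\frac{\sum_l\EE N_l^2}{n(n-1)}\le\frac{8\Lambda^8}{n-1}.
\]
So an index is good with probability $1-O(1/\Lambda)$. With probability $1-o(1)$, the sets $A_0\subset A$ and $A_0^*\subset A^*$ of good indices both have size $(1-o(1))a$.

Realize $(B,A,A^*)$ by applying a uniform relabelling $\sigma$ of $[n]$ to an independent copy of this triple. Condition on a copy for which the last event holds. The sets of the good indices are then disjoint sets of given sizes, placed uniformly at random by $\sigma$, independently of $X$. Put $K=\bigcup_{i\in A_0}K_i$, so that $|K|\le n/\Lambda^4$.

Deleting from $U$ the generators outside $A_0\times A_0^*$ can only decrease the left side of \eqref{eq:goal}. Let $v_i\subset A_0^*$ be the set of remaining donors of $i\in A_0$. For $v\subset A_0^*$, let $Y(v)=\sum_{j\in v}\sum_{l\in K_j}X(l)$, which depends only on $\sigma$ and $X(K^c)$. After the deletion, $X'=B^{-1}UBX$ satisfies
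\[
X'(K^c)=X(K^c),\qquad X'(l)=X(l)+Y(v_i)\quad\text{for }l\in K_i,\ i\in A_0 .
\]
As the $v_i$ are independent,
\[
\Ent(X'|\sigma)-\Ent(X)=\I\big((v_i)_{i\in A_0};X'\,|\,\sigma\big)\ge\sum_{i\in A_0}\I(v_i;X'|\sigma).
\]
It remains to show that each term is at least $(p-o(1))m\log n$. Fix $i\in A_0$.

\smallskip\emph{Step 3: a predictable row.} We claim that
\begin{equation}\label{eq:pred}
\PP\big(\exists\,l\in K_i:\ \iota(l|K^c)\ge d\big)\ge p-o(1).
\end{equation}
List $K^c$, then $K\setminus K_i$, then $K_i$, each in uniform order. The result is a uniform ordering $l_1,\dots,l_n$ of $[n]$. For $t<n-|K|$, let
\[
S_t=\{l_1,\dots,l_t\},\qquad G_t=\{l\notin S_t:\ \iota(l|S_t)\ge2d\},
\]
and let $N$ count the $t$ with $l_{t+1}\in G_t$. The chain rule gives $\log f(X)\le2dn+k(|K|+N)$. So $N\ge n/(2\Lambda)$ whenever $\log f(X)\ge nk/\Lambda$.

Let $t^*$ be the first $t<n-|K|$ with $|G_t|\ge(n-t)/\Lambda^2$, if there is one. Given $X$, this is a stopping time for the ordering, and $\EE[N;t^*=\infty]\le n/\Lambda^2$. Hence $\PP(t^*<\infty)\ge p-2/\Lambda$. Given $X$ and the ordering up to $t^*<\infty$, the set $K_i$ is a uniform subset of the remaining indices, of size at least $\Lambda^3$. It misses $G_{t^*}$ with probability at most $e^{-\Lambda}$. Finally, by \eqref{eq:lr}, the probability that $\iota(l|S_t)-\iota(l|K^c)\ge d$ for some $t$ and some $l\in K_i$ is at most $n^2e^{-d}=o(1)$. This proves \eqref{eq:pred}.

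\smallskip\emph{Step 4: decoding.} Condition on $|v_i|\le2m$ and on its value. A decoder is given $\sigma$, $X'$, and an index $l$ as in \eqref{eq:pred} if one exists. Let $\nu$ be the conditional density of $X(l)$ given $X(K^c)$. The decoder returns a set $v$ of size $|v_i|$ that maximizes $\nu(X'(l)+Y(v))$. If such an $l$ exists and the decoder errs, then for some $l\in K_i$ and some $v\neq v_i$,
\begin{equation}\label{eq:err}
\nu\big(X(l)+Y(v\triangle v_i)\big)\ge\nu(X(l))\ge e^d .
\end{equation}

Fix $K$, $l$, $X(K^c)$, $v_i$ and $v$, and let $r=|v\triangle v_i|\le4m$. Over the remaining randomness of $\sigma$, the vector $Y(v\triangle v_i)$ is the sum of $w$ rows of $X(K^c)$ sampled without replacement, independently of $X(l)$. Here $r\Lambda^3\le w\le r\Lambda^5=o(\sqrt n)$. Comparing with sampling with replacement at most doubles probabilities. Let $Q$ be convolution by the empirical measure of $X(K^c)$, and let $g=\sqrt\nu\,\ind_{\{\nu\ge e^d\}}$. Since $\nu(y)\le\sqrt{\nu(y)\nu(y')}$ when $\nu(y')\ge\nu(y)$, the probability of \eqref{eq:err} is at most $2\langle g,Q^wg\rangle$. The inner product is taken for the uniform probability on $V$. We have $\|g\|_2\le1$, and the support of $g$ has measure at most $e^{-d}$.

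If $k$ is not large, then by \eqref{eq:hoeff} the family $X(K^c)$ is $\frac32\beta$-balanced with probability $1-o(1)$. In that case
\[
\langle g,Q^wg\rangle\le e^{-d}+(3\beta/2)^w .
\]

If $k$ is large, use $\langle g,Q^wg\rangle\le C\sqrt w\,\langle g,e^{w(Q-I)}g\rangle$, which holds because $g\ge0$. The operator $e^{w(Q-I)}$ is a product of commuting factors with spectrum in $[0,1]$, one for each row of $X(K^c)$. Keep only the factors of a maximal independent set of rows. Their span has codimension at most $|K|\le d/2$. On each of its cosets, we obtain the hypercube noise operator $T_\varrho$ with $\varrho=e^{-2w/|K^c|}$, and the support of $g$ has relative measure at most $e^{-d/2}$. The Bonami--Beckner inequality \cite{OD} states that $\langle g,T_\varrho g\rangle\le\|g\|_{1+\varrho}^2$. With H\"older's inequality, it yields
\[
\langle g,Q^wg\rangle\le C\sqrt w\,\exp\Big(-\frac d2\cdot\frac{1-\varrho}{1+\varrho}\Big)\le C\sqrt w\,e^{-wd/(4n)} .
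\]

In all three ranges these bounds are $O(n^{-3r})$, uniformly in $r\le4m$. Indeed, $\beta=n^{-\eps}$ and $\Lambda\to\infty$ for small $k$; $\Lambda\ge\log^5n$ for medium $k$; and $\Lambda^3d/n\ge\log^{50}n$ for large $k$. There are at most $n^{r+1}$ pairs $(l,v)$ for each $r$, so the decoder succeeds with probability at least $p-o(1)$.

Given its size, $v_i$ is uniform, and the index $l$ carries entropy $O(\log n)$. Fano's inequality gives
\[
\I(v_i;X'|\sigma)\ge(p-o(1))\,\EE\Big[\log\binom{|A_0^*|}{|v_i|};\,|v_i|\le2m\Big]-O(\log n).
\]
Since $|v_i|/m\to1$ in probability and $|A_0^*|/m=n^{1-o(1)}$, the right side is $(p-o(1))m\log n$.
\end{proof}

\begin{proposition}\label{prop:main}
Let $X_0=x$, with $x\in\cG_{\beta/2}$ unless $k$ is large. There is a time $t_1\le(1+\eps)\tent$ at which $X_{t_1}$, conditioned on an event of probability $1-o(1)$, has density at most $e^{nk/\Lambda+1}$.
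\end{proposition}
\begin{proof}
Let $f_t$ be the density of $X_t$ and $p(t)=\PP(\log f_t(X_t)\ge nk/\Lambda)$. By Lemma \ref{lem:burn}, Proposition \ref{prop:rate} applies from every time $t$. As $\int_0^\infty R(t)\,dt\le\tent\,n\log n$, we obtain
\[
\int_0^{(1+\eps)\tent}p(t)\,dt\le(1+o(1))\tent .
\]
By Lemma \ref{lem:count}, $p(t)\to1$ uniformly on $[0,(1-\eta)\tent]$, for every fixed $\eta>0$. So the integral of $p$ over $[\tent,(1+\eps)\tent]$ is $o(\tent)$, and $p(t_1)=o(1)$ for some $t_1$ in this interval. Condition on $\{\log f_{t_1}(X_{t_1})<nk/\Lambda\}$.
\end{proof}

\section{The remaining entropy}\label{sec:rest}

\subsection*{Large $k$}

\begin{proposition}\label{prop:large}
Let $k$ be large, and let $X_0\in\cX$ have density at most $e^L$, where $L=2n^2/\log^{30}n$. Then $\D(X_t)\le C\sqrt L$ for $t\ge C\sqrt L\log^4n$.
\end{proposition}
\begin{proof}
Write $X=X_0$, let $r$ be an even integer with $4\sqrt L\le r\le5\sqrt L$, and put $\gamma=\D(X)-\D(X_{\log^3n+1})$. We will show that
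\begin{equation}\label{eq:lw}
\D(X)\le4r(\gamma+1)+1 .
\end{equation}
Then each period of length $\log^3n+1$ takes the deficit from $\D$ to at most $(1-\frac1{4r})\D+2$. The density bound persists, so $O(r\log n)$ periods suffice.

For subspaces $E\subset\FF^n$ and $W\subset V$, let $X_{E,W}$ be the class of $X$ modulo $E\otimes V+\FF^n\otimes W$. Let $\ell(E,W)=\D(X)-\D(X_{E,W})$. This is the entropy gained by adding to $X$ a uniform element of that subspace, so it is subadditive by Lemma \ref{lem:comm}. Take $E$ and $W$ to be spanned by $r$ independent uniform vectors each. We prove \eqref{eq:lw} by showing that $\EE\,\ell(E,W)\le4r(\gamma+1)$ and $\EE\,\D(X_{E,W})\le1$.

\smallskip\emph{The first bound.} Choose $s\in[\log^3n,\log^3n+1]$ with $R(s)\le\gamma$, and let $B=B_s$. The cutoff theorem of \cite{BP} for one column, with submultiplicativity, shows that each row of $B$ and each column of $B^{-1}$ is within $n^{-3}$ of uniform on $\FF^n$.

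Let $U_i$ add to row $i$ a uniform subset of the other rows. By Lemma \ref{lem:comm}, the average over $i$ of $\Gamma(U_i,X_s)$ is at most $\gamma/2$. Conditioning on $B$, we see that the average of $\Gamma(B^{-1}U_iB,X)$ over $i$ and $B$ is at most $3\gamma/2$. Now $B^{-1}U_iB=I+u\varphi^\top$, where $u=B^{-1}e_i$ and $\varphi$ is uniform in $u^\perp$. For fixed $u\neq0$, this map preserves $X_{\langle u\rangle,0}$, and it sends a given $X$ to a uniform element of a set of size at least $q/2$. So it gains entropy at least $\ell(\langle u\rangle,0)-\log2$. All these gains lie in $[0,n]$, whence $\EE\,\ell(\langle u\rangle,0)\le2\gamma+2$ for uniform $u$.

Apply the same argument to the noise that adds row $j$ to a uniform subset of the other rows. For $\varphi$ uniform, $u$ uniform in $\varphi^\perp$, and $X'=(I+u\varphi^\top)X$, it gives $\Ent(X'|\varphi)-\Ent(X)\le2\gamma+o(1)$. The vector $y=X^\top\varphi=X'^\top\varphi$ is uniform and independent of $X$. Both $y$ and $X_{0,\langle y\rangle}$ are functions of $(X',\varphi)$, so
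\begin{align*}
\Ent(X'|\varphi)+n\log2&\ge\Ent(y)+\Ent(X_{0,\langle y\rangle}|y)+\Ent(\varphi|y,X)+\Ent(X'|\varphi,X)\\
&\ge\Ent(X_{0,\langle y\rangle}|y)+\big(k+(n-k)+(n-1)\big)\log2-o(1).
\end{align*}
Hence $\EE\,\ell(0,\langle y\rangle)\le2\gamma+2$ for uniform $y$. Subadditivity gives the first bound.

\smallskip\emph{The second bound.} Up to an exponentially small error, we may take $E^\perp$ to be spanned by a uniform linearly independent family $\psi_1,\dots,\psi_{n-r}$. Let $\xi_t=X^\top\psi_t$. For fixed $\psi$'s, let $\nu_t$ be the conditional density of $\xi_t$ given $\xi_1,\dots,\xi_{t-1}$. Over the choice of $W$, the mean of the average of $\nu_t$ on $\xi_t+W$ is at most $1+2^{-r}\nu_t(\xi_t)$. By the chain rule and Jensen's inequality,
\begin{align*}
\EE\,\D(X_{E,W})&\le o(1)+\sum_t\EE\log\big(1+2^{-r}\nu_t(\xi_t)\big)\\
&\le o(1)+\sum_t\Big(2^{-r}e^{r/2}+n\,\PP\big(\nu_t(\xi_t)>e^{r/2}\big)\Big).
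\end{align*}
Fix $\psi_1,\dots,\psi_{t-1}$, and let $p(X)$ be the proportion of admissible $\psi_t$ for which $\nu_t(\xi_t)>e^{r/2}$. For each $\psi_t$, this event puts $\xi_t$ in a set of measure at most $e^{-r/2}$ determined by $\xi_1,\dots,\xi_{t-1}$.

Keep these sets fixed, let $\widetilde X$ be uniform on $V^n$, and sample $h=r/2$ values of $\psi_t$ independently. Each sample lies in the span of $\psi_1,\dots,\psi_{t-1}$ and the earlier samples with probability at most $2^{h-r}$. Otherwise, $\widetilde X^\top\psi_t$ is uniform given the earlier values. Thus $\EE\,p(\widetilde X)^h\le(e^{-r/2}+2^{-r/2})^h$, and
\[
\EE\,p(X)\le\big(e^L\,\EE\,p(\widetilde X)^h\big)^{1/h}\le2e^{r/8}2^{-r/2}.
\]
This is exponentially small in $r$, which proves the second bound.
\end{proof}

\subsection*{Small and medium $k$}

Let $F_a(t)$ be the average of $\D(X_t(A))$ over sets $A$ of $a$ rows, and let $\Delta_a=F_a-F_{a-1}$. Conditioning reduces entropy, so $0\le\Delta_1\le\dots\le\Delta_n$ and $F_a\le\frac anF_n$. We will bound the full deficit $F_n$ by the deficit of a marginal at earlier times. Put $\ell=\log(2/(3\beta))$, and write $\langle\cdot\rangle$ for the uniform average on $V$.

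\begin{lemma}\label{lem:light}
Let $\nu$ be a density on $V$, and let $Q$ be convolution by the empirical measure of an $e^{-\ell}$-balanced family. For every $\theta\ge\ell$,
\[
\D(\nu)-\D(Q\nu)\ge c\max\Big\{\frac{\D(\nu)}k,\ \frac\ell\theta\Big(\D(\nu)-\big\langle\nu\log\nu\,\ind_{\{\log\nu>\theta\}}\big\rangle\Big)\Big\}.
\]
\end{lemma}
\begin{proof}
Let $\delta$ be the left side, $g=\sqrt\nu$, $g'=\sqrt{Q\nu}$, and $\mathcal V=\Var g+\Var g'$. If $y$ has density $\nu$ and $y'\sim Q(y,\cdot)$, then $\delta=\EE\log(\nu(y)/Q\nu(y'))$. By Jensen's inequality, for every function $\psi$,
\[
\langle\nu\psi\rangle-\delta\le2\log\langle ge^{\psi/2},Qg'\rangle\le2\big(\langle ge^{\psi/2},Qg'\rangle-1\big).
\]
As $e^{-\ell}\le3/4$, we have $\langle g,Qg'\rangle\le\langle g\rangle\langle g'\rangle+3\mathcal V/8\le1-\mathcal V/8$. The choice $\psi=0$ therefore gives $\mathcal V\le4\delta$.

Now take $\psi=\min\{\log\nu,\ell\}\ind_{\{\nu\ge4\}}$ and $h=g(e^{\psi/2}-1)$. Let $m=\langle\nu\ind_{\{\nu\ge4\}}\rangle$, so that $m\le4\langle(g-1)^2\rangle\le8\mathcal V$. We have $\langle h\rangle\le m$ and $\|h\|_2\le e^{\ell/2}\sqrt m$. Hence $\langle h,Qg'\rangle\le m+\sqrt{m\mathcal V}\le11\mathcal V$, and $\langle\nu\psi\rangle\le89\delta$.

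Let $\phi(x)=x\log x-x+1\ge0$, so that $\D(\nu)=\langle\phi(\nu)\rangle$. We have $\phi(\nu)\le C(g-1)^2$ where $\nu<4$, and $\phi(\nu)\le\nu\log\nu$ where $\nu\ge1$. It follows that
\[
\big\langle\phi(\nu)\min\{1,\ell/\log_+\nu\}\big\rangle\le C\delta .
\]
Since $\log\nu\le k$, this implies both bounds.
\end{proof}

\begin{proposition}\label{prop:marg}
Let $X_0\in\cX$ have density at most $e^L$, and assume $\PP(X_t\notin\cG_\beta)\le n^{-10}$ for all $t$. Let $a_0=n/2$ if $k$ is medium, and let $n^{0.9}\le a_0\le n/2$ if $k$ is small. Put $\rho=\ell/(\log n+L/n)$. Then
\[
F_n(s)\le\max_{t\le s}F_{a_0}(t)+\frac1n\qquad\text{for }s\ge\frac C\rho\log\frac{2kn}{a_0}.
\]
\end{proposition}
\begin{proof}
We may assume $L\le nk$, so that $c/k\le\rho\le1$. For $a_0<a\le n$, let $u=n-a$. Let $b=0$ if $a\ge n/2$, and $b=\sqrt n$ otherwise. We first prove that
\begin{equation}\label{eq:pde}
F_a'\le\frac{au}{n-1}(\Delta_{a+b+1}-\Delta_a)-v_a\Delta_a+n^{-4},\qquad v_a=ca\Big(\frac1k+\frac{\rho u}n\Big),
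\end{equation}
where the first term is absent if $u=0$.

\smallskip\emph{Step 1: two kinds of donors.} Fix $t>0$ and write $X=X_t$. Choose uniformly a set $A$ of size $a$, an element $i\in A$, and a set $T\subset A^c$ of size $b$. These choices are conditioned on in all the deficits below. Put $S=(A\cup T)\setminus\{i\}$ and
\[
\alpha=\iota(i|S),\qquad\theta=400(\log n+L/u),\qquad\mathfrak h=\EE[\alpha;\alpha>\theta],
\]
with $\theta=\infty$ if $u=0$. Then $\EE\alpha=\Delta_{a+b}$ and $\ell/\theta\ge c\rho u/n$.

Let $J$ be uniform in $S$ if $a\ge n/2$, and uniform in $T$ otherwise. By \eqref{eq:hoeff}, the family from which $X(J)$ is drawn is $e^{-\ell}$-balanced, except with probability $2n^{-10}$. Lemma \ref{lem:light} gives
\begin{equation}\label{eq:light}
\D\big(X(i)+X(J)\,|\,X(S)\big)\le\Delta_{a+b}-\frac ck\Delta_{a+b}-\frac{c\rho u}n(\Delta_{a+b}-\mathfrak h)_++n^{-6}.
\end{equation}
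For $u>0$ we also claim that, on average over $j\notin A\cup T$,
\begin{equation}\label{eq:heavy}
\D\big(X(i)+X(j)\,|\,X(S)\big)\le\Delta_{a+b+1}-\mathfrak h/2+n^{-6}.
\end{equation}
The left side is $\EE\zeta_j$, where $\zeta_j$ is the logarithm of the conditional density of $X(i)+X(j)$ given $X(S)$, evaluated at its value. Let $\alpha_j=\iota(i|S\cup\{j\})$ and $\gamma_j=\iota(j|S\cup\{i\})$. By \eqref{eq:lr}, each of $e^{\zeta_j-\alpha_j}$, $e^{\zeta_j-\gamma_j}$ and $e^{\alpha-\alpha_j}$ has mean at most $1$. Let $Y_j=\alpha_j$ on $\{\alpha\le\theta\}$, and $Y_j=\gamma_j+\theta/8$ elsewhere. Then $\EE e^{\zeta_j-Y_j}\le1+e^{-\theta/8}$ and $\EE(\alpha-\alpha_j-\theta/8)_+\le e^{-\theta/8}$. Therefore
\[
\EE\zeta_j\le\EE Y_j+e^{-\theta/8}\le\EE\alpha_j-\EE\big[\alpha-\gamma_j-\theta/4;\ \alpha>\theta\big]+2e^{-\theta/8}.
\]
Let $f$ and $f'$ be the densities of $X$ and $X(A\cup T)$, evaluated at their values. Both $e^{\sum_j\gamma_j}f'/f$ and $1/f'$ have mean at most $1$, and $f\le e^L$. So $\sum_j\gamma_j\le L+40\log n$, except with probability $2n^{-20}$. There are at least $u/2$ indices $j$, so the average of $\gamma_j$ is then at most $\theta/4$; it is always at most $k$. Since $\alpha-\theta/2\ge\alpha/2$ on $\{\alpha>\theta\}$, this proves \eqref{eq:heavy}.

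\smallskip\emph{Step 2: the differential inequality.} Let $\nu$ be the conditional density of $X(i)$ given $X(A\setminus\{i\})$. Differentiation gives
\[
-F_a'=\frac a{n-1}\,\EE\sum_{j\ne i}G_j,\qquad G_j=\log\nu(X(i))-\log\nu(X(i)+X(j)).
\]
For $j\in A$, the mean of $G_j$ is a relative entropy, so it is non-negative. By Gibbs' inequality and monotonicity under conditioning, $\EE G_J$ is at least $\Delta_a$ minus the left side of \eqref{eq:light}. The same holds for the average of $\EE G_j$ over $j\notin A\cup T$, with \eqref{eq:heavy}.

If $a\ge n/2$, use \eqref{eq:light} for the donors in $A$ and \eqref{eq:heavy} for the others. If $a<n/2$, discard the donors in $A$. Both $J$ and $j$ are then uniform in $A^c$, and we average the two bounds. In either case \eqref{eq:pde} follows from $(\Delta_{a+b}-\mathfrak h)_++\mathfrak h\ge\Delta_{a+b}\ge\Delta_a$.

\smallskip\emph{Step 3: a maximum principle.} Put
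\[
\lambda=\rho\log^2n,\qquad\Phi_a=\sum_{a_0<a'\le a}\frac1{v_{a'}},\qquad h_a(t)=nk\,e^{\lambda(\Phi_a-t/2)},\qquad s_0=2\Phi_n+\frac2\rho .
\]
Then $s_0\le C\rho^{-1}\log(2kn/a_0)\le n^2$. With $M=\max_{t\le s_0}F_{a_0}(t)$, we claim that
\[
F_a(t)<M+2n^{-4}(1+t)+h_a(t)\qquad\text{for }a_0\le a\le n,\ t\le s_0 .
\]
The case $a=n$, $t=s_0$ proves the proposition, because $h_n(s_0)=nke^{-\log^2n}$ and $F_n$ is non-increasing.

Suppose equality first occurs at $(t,a)$. Then $t>0$, $a>a_0$, and $F_a'\ge2n^{-4}-\lambda h_a/2$. Moreover $F-h$ is maximal at $a$, so $\Delta_a\ge h_a-h_{a-1}$. If $u>0$, monotonicity of $\Delta$ also gives
\begin{align*}
(b+1)(\Delta_{a+b+1}-\Delta_a)&\le F_{a+2b+1}-F_a-(2b+1)\Delta_a\\
&\le h_{a+2b+1}-h_a-(2b+1)(h_a-h_{a-1}).
\end{align*}
We have $|v_{a+1}-v_a|\le C\rho$ and $(b+1)\log^2n=o(v_a)$. The latter holds because $v_a\ge c\log^5n$ for $a\ge n/2$, and $v_a\ge n^{0.8}$ otherwise. Hence $v_a(h_a-h_{a-1})=(1-o(1))\lambda h_a$, and the second differences of $h$ between $a-1$ and $a+2b+1$ are $O(\lambda h_a\rho\log^2n/v_a^2)$. Since $\rho au/(n-1)\le Cv_a$, the first term of \eqref{eq:pde} is at most
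\[
C\lambda h_a(b+1)\log^2n/v_a=o(\lambda h_a).
\]
Thus $F_a'\le-(1-o(1))\lambda h_a+n^{-4}$, a contradiction.
\end{proof}

For small $k$, the time $\trow$ enters through the next estimate.

\begin{proposition}\label{prop:perc}
Let $k$ be small, $X_0=x\in\cG_{\beta/2}$, and $a=ne^{-10\sqrt{\log n}}$. Then $F_a(t)\le2$ for all $t\ge(1+\eps)\trow$.
\end{proposition}
\begin{proof}
Put $\tau=\sqrt{\log n}$, $w=\log^{201}n$, $\delta=3we^{-\tau}$ and $N=\lceil(1+\eps/2)\trow/\tau\rceil$. Then $\delta^N\le e^{-(1+\eps/3)\trow}$. Let $s_r=t-(N-r)\tau$ for $0\le r\le N$. Fix a set $S_N$ of $a$ rows. We construct sets $S_{N-1},\dots,S_0$ of size $a$ by going backwards in time.

\smallskip\emph{Step 1: one interval.} Declare each row of $S_r$ active, and make it the root of a tree. Read the steps in $(s_{r-1},s_r]$ in reverse order. When the recipient is active and the donor is not, the donor becomes active and joins the recipient's tree. When both are active, call the step a \emph{collision}. Let $\Phi_r$ be the set of roots whose tree has more than $w$ rows and takes part in no collision. For $i\in\Phi_r$, the row $X_{s_r}(i)$ is the sum of $X_{s_{r-1}}$ over the tree of $i$. The values of the other roots are linear functions of $X_{s_{r-1}}$ on the union of their trees.

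The trees are dominated by independent Yule processes, with equality for trees that have no collision. When $m$ rows are active, collisions occur at rate at most $m^2/(n-1)$. By geometric, Poisson and binomial tail bounds, the following all hold with probability at least $1-n^{-20}$:
\begin{itemize}
\item every tree has at most $e^\tau\log^2n$ rows;
\item there are at most $ae^{-7\tau}$ collisions;
\item at most $2awe^{-\tau}$ collision-free trees have $w$ rows or fewer.
\end{itemize}
Call the interval \emph{typical} in this case. Then $|S_r\setminus\Phi_r|\le\delta a$, and the trees of $S_r\setminus\Phi_r$ contain at most $a$ rows. Complete their union to a set $S_{r-1}$ of size $a$ by a fixed rule, and write
\[
X_{s_r}(S_r\setminus\Phi_r)=M_r\,X_{s_{r-1}}(S_{r-1}).
\]
The rows of $M_r$ are linearly independent, since they come from an invertible matrix. If the interval is not typical, set $\Phi_r=S_{r-1}=S_r$. Given the later intervals, the law of $\Phi_r$ is invariant under permutations of $S_r$. Hence
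\begin{equation}\label{eq:miss}
\PP(T\cap\Phi_r=\emptyset\mid\text{later intervals})\le\delta^{|T|}\qquad\text{for all }T\subset S_r .
\end{equation}

\smallskip\emph{Step 2: the rows in $\Phi_r$ are nearly uniform.} Condition on a typical exploration with the labels of its non-root rows erased. These labels form a uniform injection into $S_r^c$. Condition also on $X_{s_{r-1}}\in\cG_\beta$, and on all labels except $w$ non-root labels in the tree of one $i\in\Phi_r$. Then $X_{s_r}(i)$ is a known vector plus the sum of $w$ vectors sampled without replacement from an $o(1)$-balanced family of size $n-o(n)$.

We may draw this sample by choosing $w$ disjoint random groups of size $n/(2w)$, and then one vector from each group. By \eqref{eq:hoeff}, the sum is within $q2^{-w}+2qwe^{-cn/w}\le n^{-20}$ of uniform. So $X_{s_r}(\Phi_r)$ is within $n^{-19}$ of uniform, given $X_{s_{r-1}}$ and $\Sigma_r=(\Phi_r,S_{r-1},M_r)$.

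Condition on $X_{s_0}$. Define $Y_0=X_{s_0}(S_0)$, and let $Y_r\in V^{S_r}$ be equal to $M_rY_{r-1}$ on $S_r\setminus\Phi_r$, with fresh uniform rows on $\Phi_r$. Given $\Sigma_1,\dots,\Sigma_N$, the steps of different intervals are independent. We can therefore couple the two processes one interval at a time. By Lemma \ref{lem:burn}, this makes $X_t(S_N)=Y_N$ with probability at least $1-n^{-18}$. By Fano's inequality, their deficits differ by at most $\log2+o(1)$. By convexity, it remains to prove that $\D(Y_N)\le1$ for each value of $X_{s_0}$.

\smallskip\emph{Step 3: a second moment.} Let $\cC$ be the space of $v\in\FF^{S_N}$ such that $v$ vanishes on $\Phi_N$, $M_N^\top v$ vanishes on $\Phi_{N-1}$, and so on down to $\Phi_1$. Given the $\Sigma_r$, the matrix $Y_N$ is uniform on an affine subspace whose direction has annihilator $\cC\otimes V$.

A subspace of $\FF^{S_r}$ of dimension $m$ is determined by some set $T$ of $m$ coordinates. Its vectors vanishing on $\Phi_r$ form a space of dimension $m'\le|T\setminus\Phi_r|$. By \eqref{eq:miss}, $\EE(1+z)^{m'}\le(1+\delta z)^m$ for $z\ge0$. As the maps $M_r^\top$ are injective, iteration shows that for every fixed subspace $\cC'$,
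\[
\EE(1+z)^{\dim(\cC\cap\cC')}\le(1+\delta^Nz)^{\dim\cC'} .
\]
In particular $\EE\dim\cC\le a\delta^N$, so $\D(Y_N)\le ka\delta^N$. This is at most $1$ when $q\ge n$.

If $q<n$, let $\cC'$ be an independent copy of $\cC$. The inner product of the densities of the two corresponding affine subspaces is at most $q^{\dim(\cC\cap\cC')}$. Bounding the deficit by the logarithm of the second moment of the density, we get
\[
e^{\D(Y_N)}\le\EE\,q^{\dim(\cC\cap\cC')}\le\EE(1+q\delta^N)^{\dim\cC'}\le(1+q\delta^{2N})^a\le e,
\]
because $e^{2\trow}=nq$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

\subsection*{Upper bound in continuous time}

We show that, uniformly in the starting point, $X_t$ is within $o(1)$ of $\pi$ at time $(1+C\eps)t_\star$, with $C$ absolute. Conditioning on an event of probability $1-o(1)$ changes all later laws by $o(1)$ in total variation, and multiplies them by at most $1+o(1)$. In particular, by Lemma \ref{lem:burn}, the assumption on $\cG_\beta$ in Proposition \ref{prop:marg} survives the conditionings below.

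\smallskip\emph{Large $k$.} Here $\Lambda=\log^{30}n$. Apply Proposition \ref{prop:main}, then Proposition \ref{prop:large}, then Lemma \ref{lem:gap}. The last two stages take time at most $n/\log^{10}n=o(\tent)$.

\smallskip\emph{Medium $k$.} Apply Lemma \ref{lem:burn} and Proposition \ref{prop:main}. Then use Proposition \ref{prop:marg} with $L=nk/\Lambda+1$. Since $F_{n/2}\le F_n/2$, each application halves $F_n$ up to an error $1/n$, and takes time $O((\log n+k/\Lambda)\log n)$. After $O(\log n)$ applications, $F_n\le1$ and Lemma \ref{lem:gap} concludes. As $\Lambda\ge\log^5n$, all stages other than Proposition \ref{prop:main} take time $o(\tent)$.

\smallskip\emph{Small $k$.} By Lemma \ref{lem:burn}, at the cost of time $(1+C\eps)\log n$, we may restart the clock from a point of $\cG_{\beta/2}$. If $k\ge\log^{3/2}n$, apply Proposition \ref{prop:main} and set $L=nk/\Lambda+1$. Otherwise skip this stage and set $L=nk$.

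Apply Proposition \ref{prop:marg} with $a_0=n/(2k)$. Since $\ell\asymp\log n$, this takes time
\[
O\Big(\Big(1+\frac L{n\log n}\Big)\log(2k)\Big)=o(t_\star),
\]
and it brings the deficit below $n$. By \eqref{eq:trunc}, after one more conditioning the density is at most $e^{n\log n+1}$. From now on we may take $\rho\ge c$.

If necessary, wait until the clock shows $(1+\eps)\trow$. The conditioned law is at most twice the unconditioned one. So it has weight $1/2$ in a mixture equal to the unconditioned law, and the deficit of each of its marginals is at most twice the unconditioned deficit plus $2\log2$. By Proposition \ref{prop:perc}, it satisfies $F_a\le6$ at all later times, for $a=ne^{-10\sqrt{\log n}}$. Proposition \ref{prop:marg} with $a_0=a$ then gives $F_n\le7$ after a further time $O(\sqrt{\log n})$, and Lemma \ref{lem:gap} concludes. The total time is $(1+C\eps)\log n+(1+\eps)\max\{\trow,\tent\}+o(t_\star)$.

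\subsection*{Lower bound in continuous time}

We show that the worst-case distance tends to $1$ at time $(1-\eps-o(1))t_\star$. If $k$ is not small, then $t_\star\sim\tent$ and this follows from Lemma \ref{lem:count}.

For small $k$, start from a matrix with $k$ non-zero rows. The expected number of non-zero rows at time $t$ is at most $ke^t$. At time $(1-\eps)\log n$, there are thus at most $n^{1-\eps/2}$ of them with probability $1-o(1)$. Only $e^{o(n)}$ matrices have this property. If $\tent\ge\trow$, Lemma \ref{lem:count} shows that, after a further time $(1-\eps)\tent$, the chain lies with probability $1-o(1)$ in a set of size $o(|\cX|)$.

Otherwise, restart the clock at time $(1-\eps)\log n$. Let $O_t$ be the number of zero rows, and let $W_t=O_t+1-(n+1)/q$, so that $W_0\ge n/3$. The number $O$ decreases at rate $r_-=O(n-O)/(n-1)$, and $r_-\le W+n/q$. It increases when a non-zero row is added to an equal row. By the Cauchy--Schwarz inequality, this occurs at rate at least
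\[
r_+=\frac{n-O}{n-1}\Big(\frac{n-O}{q-1}-1\Big)_+\le\frac{4n}q .
\]
With $\lambda=(n+1)/(n-1)$, a direct computation gives
\[
r_+-r_-\ge-\lambda W+\frac{qW^2}{(n-1)(q-1)}\ge-\lambda W .
\]
Put $s=(1-\eps)\trow$ and $\theta=\min\{1,\sqrt{q/n}\}$, so that $n\theta=e^{\trow}$. Let $\theta_t$ solve $\theta_t'=\lambda\theta_t+\theta_t^2$ with $\theta_s=\theta$. Then $\theta_t\le\theta e^{-\lambda(s-t)}$ and $\theta_0\ge\theta e^{-\lambda s}/2$. The logarithmic derivative of $\EE e^{-\theta_tW_t}$ is at most the supremum over states of
\[
-\theta_t'W-\theta_t(r_+-r_-)+\theta_t^2(r_++r_-)\le5\theta_t^2n/q .
\]
Therefore
\[
\EE e^{-\theta W_s}\le e^{3-\theta_0W_0}\le\exp\big(3-ce^{\eps\trow}\big)\longrightarrow0,
\]
and $\theta W_s\to\infty$ in probability. Under $\pi$, however, $O$ is a binomial$(n,1/q)$ variable conditioned on an event of probability at least $1/4$, so $\theta W$ is tight. This proves the lower bound.

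\subsection*{Discrete time}

The number of steps made by time $t$ is Poisson with mean $nt$. Since $d(\cdot)$ is non-increasing, the lower bound gives $d((1-2\eps)nt_\star)\to1$.

For the upper bound we use Starr's maximal inequality \cite{Sta}, as in \cite{BHP}: for reversible $P$,
\[
\Big\|\sup_{j\ge0}|P^{2j}g|\Big\|_{\ell_2(\pi)}\le2\|g\|_{\ell_2(\pi)}.
\]
Fix $E\subset\cX$ and $\eta>0$, and put $s=n\log\log n$. Let $\mathcal S$ be the set of $y$ such that $|P^j(y,E)-\pi(E)|\le\eta$ for all $j\ge s$. Applying the inequality to $P^s(\ind_E-\pi(E))$ and $P^{s+1}(\ind_E-\pi(E))$ gives
\[
\pi(\mathcal S^c)\le8\eta^{-2}(1-c/n)^{2s}=o(1).
\]
So the continuous-time chain is in $\mathcal S$ at time $(1+C\eps)t_\star$ with probability $1-o(1)$. Hence the discrete chain visits $\mathcal S$ within $N=(1+2C\eps)nt_\star$ steps, with probability $1-o(1)$. By the strong Markov property, $|P^{N+s}(x,E)-\pi(E)|\le\eta+o(1)$, uniformly in $x$ and $E$. Since $s=o(nt_\star)$, and $\eps$ and $\eta$ are arbitrary, Theorem \ref{thm} follows.\qed

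\end{document}
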